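\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\pf}[1]{\medskip\noindent\textit{\textbf{Proof of #1.}}}

\title{Concentration and recurrence in locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study random walks on locally compact groups, with no assumption of smoothness or moments. We prove that a group carries an adapted recurrent random walk if and only if it has at most quadratic growth, which settles the quadratic growth conjecture. We also prove that the concentration functions of an irreducible random walk on a non-compact compactly generated group are $O(n^{-1/2})$. For such groups this gives the optimal general rate in a theorem of Jaworski, Rosenblatt and Willis.
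\end{abstract}

\section{Introduction}

Let $G$ be a locally compact group, always assumed second countable, and let $X_1,X_2,\ldots$ be independent random elements of $G$ with a common distribution $\mu$. Write $\mu^n$ for the distribution of $X_n\cdots X_1$, and for a compact set $K\subset G$ define the concentration function
$$Q_n(K)=\sup_{x\in G}\mu^n(xK).$$
The measure $\mu$ is \emph{adapted} if its support generates a dense subgroup, and \emph{irreducible} if its support generates a dense semigroup. We denote left Haar measure by $|\cdot|$. We are concerned with two questions: how fast must $Q_n(K)$ decay, and on which groups can $\sum_n\mu^n(K)$ diverge?

On the real line the first question goes back to Littlewood and Offord \cite{LO} and Erd\H{o}s \cite{E}. The Kolmogorov--Rogozin inequality \cite{Ro} gives
\begin{equation}\label{KR}
Q_n(K)=O(n^{-1/2})
\end{equation}
for every non-degenerate $\mu$. Kleitman \cite{K} extended Erd\H{o}s's bound to normed spaces. Point probabilities in non-abelian groups were estimated by Tiep and Vu \cite{TV} and by Nguyen \cite{N}, and optimal bounds were found by Ju\v{s}kevi\v{c}ius and \v{S}emetulskis \cite{JS}.

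Less is known about compact sets in general groups. Hofmann and Mukherjea \cite{HM} conjectured that $Q_n(K)\to0$ for every irreducible measure on a non-compact group. Jaworski, Rosenblatt and Willis \cite{JRW} proved this using the structure theory of totally disconnected groups. Rates of decay were obtained under further hypotheses, by Bougerol \cite{Bo} for particular classes of groups, by Retzlaff \cite{Re} for discrete groups, and by Cuny and Retzlaff \cite{CR} for spread out measures on unimodular groups. (A measure is \emph{spread out} if one of its powers is not singular with respect to Haar measure.)

Turning to the second question, call an adapted measure \emph{recurrent} if $\sum_n\mu^n(K)=\infty$ for some compact $K$, and call $G$ recurrent if it carries such a measure. We say that $G$ has \emph{at most quadratic growth} if $|K^r|=O(r^2)$ for every compact $K$. The \emph{quadratic growth conjecture} asserts that these two properties of $G$ are equivalent. It arose from a question of Kesten on countable groups and from the work of Guivarc'h, Keane and Roynette \cite{GKR}; see \cite{GR} for its history. It was proved for connected Lie groups by Baldi \cite{Ba}, for finitely generated groups by Varopoulos (see \cite{VSC}), and for $p$-adic Lie groups by Raja \cite{Ra}. Guivarc'h and Raja \cite{GR} proved it for closed subgroups of finite products of linear groups over local fields. As far as we know, the general case has remained open, and so has the validity of (\ref{KR}) in general groups.

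The difficulty is the same in both questions. A spread out walk can be compared with one that has a continuous density, and is then governed by volume growth \cite{VSC}. A finitely supported walk, in contrast, lives on a countable dense subgroup. The word metric of this subgroup need not resemble that of $G$, and sets of very small Haar measure may be almost invariant under it. Our results cover such walks.

\begin{theorem}\label{conc}
Let $G$ be compactly generated and not compact, and let $\mu$ be adapted. Suppose that no continuous homomorphism $G\to\Z$ is identically $1$ on the support of $\mu$. Then for every compact $K\subset G$ there is a constant $C$ such that
$$Q_n(K)\leq \frac{C}{\sqrt n}\qquad\text{for all } n\geq1 .$$
\end{theorem}

The hypothesis on homomorphisms holds if $\mu$ is irreducible or symmetric, or if $G$ is connected. The simple random walk on $\Z$ shows that the exponent cannot be improved. The proof uses no structure theory beyond the description of groups with a dense cyclic subgroup.

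\begin{theorem}\label{rec}
A locally compact group is recurrent if and only if it has at most quadratic growth.
\end{theorem}

The easy implication, from growth to recurrence, is known and is included for completeness. For the other one we combine the results of \cite{Ba,GR} on Lie groups with the following new case.

\begin{proposition}\label{td}
Let $G$ be totally disconnected and compactly generated. If $G$ does not have at most quadratic growth, then $\sum_n\mu^n(K)<\infty$ for every adapted $\mu$ and every compact $K$.
\end{proposition}

\textbf{Remark 1.} The point mass at $1\in\Z$ shows that the hypothesis on homomorphisms in Theorem~\ref{conc} is needed. So is compact generation. Let $G$ be the union of a strictly increasing sequence of finite groups $G_j$, and let $\mu$ be the mixture of their uniform distributions with weights $a_j>0$. Then $\mu^n(\{1\})\geq(a_1+\cdots+a_j)^n/\#G_j$, which rules out any prescribed rate when the $a_j$ decrease fast enough.

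\textbf{Remark 2.} Applied to the distribution of $X_1^{-1}$, Theorem~\ref{conc} bounds $\sup_x\mu^n(Kx)$ as well. Its proof also works for independent steps with different distributions, provided that all of them dominate $\delta\mu$ for a fixed $\delta>0$.

\medskip
Theorem~\ref{conc} rests on an exact inequality of Littlewood--Offord type. Let $V\subset G$ be non-empty and compact. We say that a tuple $(g_1,\ldots,g_p)\in G^p$ \emph{displaces} $V$ if for every non-empty finite $B\subset G$ there are $b\in B$ and indices $i,j$ such that
\begin{equation}\label{disp}
g_i^{-1}bV\cap g_j^{-1}BV=\emptyset .
\end{equation}
Note that (\ref{disp}) forces $i\neq j$.

\begin{proposition}\label{lo}
Let $Y_1,\ldots,Y_n$ be independent random elements of $G$ and let $\theta>0$. Suppose that for each $t$ there are disjoint Borel sets $O_1,\ldots,O_p$ with $\P(Y_t\in O_i)\geq\theta$ for all $i$, such that every tuple in $O_1\times\cdots\times O_p$ displaces $V$. Then for every set $B\subset G$ with at most $k$ elements
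$$\P(Y_n\cdots Y_1\in BV)\leq\P(\eta_1+\cdots+\eta_n\in(-k,k]),$$
where the $\eta_t$ are independent and take the values $1,-1,0$ with probabilities $\theta,\theta,1-2\theta$.
\end{proposition}

For $V=\{1\}$, $p=2$ and $\theta=\frac12$ this is Erd\H{o}s's bound in the form given in \cite{JS} for torsion-free groups, and it is attained in $\Z$.

Our method for Theorem~\ref{conc} comes from \cite{JS}, where a general step is first split into two-point steps. A two-point step leads to two translates of a finite set. As these differ, a point can be transferred from one to the other, and an induction over sets of all sizes follows. That induction originates in \cite{K} and \cite{DJS}. In Proposition~\ref{lo} we run it with translates of $V$ in place of points. A single pair of elements may then fail to displace $V$, as two rotations of the plane about a common centre show. Lemma~\ref{escape} overcomes this with a finite tuple, from which the pair is chosen after the set is known. The proof of Proposition~\ref{td} uses Lemma~\ref{average}, where we match each element $u$ of a compact open subgroup with $su$, and replace both by elements that the walk can reach. The rest of that proof is a comparison of Dirichlet forms, a technique due in this setting to Baldi, Lohou\'e and Peyri\`ere \cite{BLP} and to Varopoulos.

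\section{An open problem}

Theorem~\ref{conc} has the best exponent valid in all groups, but faster growth should force faster decay. The proof of Theorem~\ref{rec} shows that a series converges and gives no sharp bound on its terms.

\medskip
\textbf{Conjecture.} Let $G$ be unimodular and generated by a compact symmetric neighbourhood $K$ of the identity with $|K^r|\geq cr^D$ for some $c>0$ and all $r\geq1$. Let $\mu$ be adapted and not carried by a coset of a proper closed normal subgroup. Then $Q_n(K)=O(n^{-D/2})$.

\medskip
Theorem~\ref{conc} is the case $D=1$, and for spread out measures the statement is proved in \cite{CR}. To reach it by our induction one would have to transfer about $k^{1-1/D}$ of the $k$ translates of $V$ at each step. We know how to transfer only one.

\section{Proofs}

We begin with the induction.

\pf{Proposition~\ref{lo}}
Let $M_t(k)$ be the supremum of $\P(Y_t\cdots Y_1\in BV)$ over sets $B$ with at most $k$ elements, and let $\Psi_t(k)=\P(\eta_1+\cdots+\eta_t\in(-k,k])$. We prove that $M_t(k)\leq\Psi_t(k)$ for all $k$ by induction on $t$. This is clear if $t=0$ or $k=0$, so let $t,k\geq1$.

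Fix a non-empty $B$ with at most $k$ elements, and let $\varphi$ be the distribution of $Y_{t-1}\cdots Y_1$. Suppose that $(g_1,\ldots,g_p)$ displaces $V$, and choose $b,i,j$ as in (\ref{disp}). Moving $g_i^{-1}bV$ from one set to the other gives
\begin{align*}
\varphi(g_i^{-1}BV)+\varphi(g_j^{-1}BV)
&\leq\varphi\big(g_i^{-1}(B\setminus\{b\})V\big)+\varphi\big((g_j^{-1}B\cup\{g_i^{-1}b\})V\big)\\
&\leq\Psi_{t-1}(k-1)+\Psi_{t-1}(k+1).
\end{align*}
Hence
\begin{equation}\label{tuple}
\sum_{l=1}^p\varphi(g_l^{-1}BV)\leq(p-2)\Psi_{t-1}(k)+\Psi_{t-1}(k-1)+\Psi_{t-1}(k+1).
\end{equation}
Let $\kappa_l$ be the distribution of $Y_t$ conditioned on $Y_t\in O_l$. The distribution of $Y_t$ is the sum of $\theta(\kappa_1+\cdots+\kappa_p)$ and a non-negative measure of mass $1-p\theta$. We integrate (\ref{tuple}) against $\kappa_1\times\cdots\times\kappa_p$ and use $\varphi(g^{-1}BV)\leq\Psi_{t-1}(k)$ on the remaining mass. This yields
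$$\P(Y_t\cdots Y_1\in BV)\leq(1-2\theta)\Psi_{t-1}(k)+\theta\Psi_{t-1}(k-1)+\theta\Psi_{t-1}(k+1).$$
The intervals $(-k-1,k-1]$ and $(-k+1,k+1]$ have union $(-k-1,k+1]$ and intersection $(-k+1,k-1]$. Conditioning on $\eta_t$ therefore shows that the right-hand side equals $\Psi_t(k)$. \qed

\medskip
The next lemma supplies the tuples. Its idea is that words in a suitable finite set leave the identity at speed two, while an almost invariant finite set would limit their speed to one.

\begin{lemma}\label{escape}
Under the hypotheses of Theorem~\ref{conc} there are an integer $m\geq1$, a compact neighbourhood $V$ of the identity, and disjoint open sets $O_1,\ldots,O_p$ with $\mu^m(O_i)>0$, such that every tuple in $O_1\times\cdots\times O_p$ displaces $V$.
\end{lemma}

\pf{Lemma~\ref{escape}}
Let $S$ be the support of $\mu$ and fix $s\in S$. Let $D_m$ be the group generated by the elements $gh^{-1}$ with $g,h\in S^m$. Since $gh^{-1}=(gs)(hs)^{-1}$ and $s(gh^{-1})s^{-1}=(sg)(sh)^{-1}$, both $D_m$ and $sD_ms^{-1}$ lie in $D_{m+1}$. It follows that the groups $s^{-a}D_ms^a$, with $a\geq0$ and $m\geq1$, form a directed family. Their union $D$ is a group normalised by $s$, and $S\subset Ds$.

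As $\mu$ is adapted, the closure $\overline D$ is normal in $G$, and the image of $s$ generates a dense subgroup of $G/\overline D$. By Weil's lemma \cite[Theorem 9.1]{HR}, this quotient is either compact or a discrete infinite cyclic group generated by the image of $s$. The second possibility is excluded by hypothesis. We can therefore choose a compact symmetric neighbourhood $K$ of the identity that generates $G$ and whose interior $K^\circ$ satisfies $G=DK^\circ$.

By compactness there is a finite set $E\subset D$ with $K^3\subset EK^\circ$. Choose $a$ and $m$ with $E\subset s^{-a}D_ms^a$. There are then distinct $h_1,\ldots,h_p\in S^m$ and an integer $\ell\geq1$ such that each $e\in E$ can be written as
$$e=s^{-a}w_e(h_1,\ldots,h_p)s^a,$$
where the word $w_e$ is a product of at most $\ell$ factors $h_jh_i^{-1}$. For $\mathbf g\in G^p$ put $E_{\mathbf g}=\{s^{-a}w_e(\mathbf g)s^a: e\in E\}$.

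Cover $K^3$ by compact sets $K_e\subset eK^\circ$, $e\in E$. The condition $K_e\subset xK^\circ$ is open in $x$. So there are disjoint open neighbourhoods $O_i$ of the $h_i$ such that $K^3\subset E_{\mathbf g}K$ for all $\mathbf g\in O_1\times\cdots\times O_p$. Each $h_i$ is in the support of $\mu^m$, so $\mu^m(O_i)>0$. For these $\mathbf g$ we have $K^{2r+3}=K^3K^{2r}\subset E_{\mathbf g}K^{2r+1}$, and by induction
\begin{equation}\label{fast}
K^{2r+1}\subset E_{\mathbf g}^{\,r}K\qquad\text{for all } r\geq1 .
\end{equation}

Let $V$ be a compact symmetric neighbourhood of the identity with $V^{2\ell}\subset K$. Suppose that some $\mathbf g=(g_1,\ldots,g_p)\in O_1\times\cdots\times O_p$ does not displace $V$. Then there is a non-empty finite $B$ with $g_jg_i^{-1}B\subset BV^2$ for all $i,j$. Consequently $w_e(\mathbf g)B\subset BK$ for all $e\in E$. The set $A=s^{-a}B$ thus satisfies $E_{\mathbf g}A\subset AK$, and so $E_{\mathbf g}^{\,r}A\subset AK^r$.

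Choose $c$ with $A\subset K^c$. Then $E_{\mathbf g}^{\,r}\subset K^{r+2c}$, and (\ref{fast}) with $r=2c+1$ gives $K^{4c+3}\subset K^{4c+2}$. Hence $G=K^{4c+2}$ is compact, a contradiction. \qed

\pf{Theorem~\ref{conc}}
Take $m$, $V$ and the $O_i$ from Lemma~\ref{escape}, and put $\theta=\min_i\mu^m(O_i)$. Cover the given compact set $K$ by $k$ left translates of $V$. Then every $xK$ is covered by $k$ such translates.

Let $q=\lfloor n/m\rfloor$. Conditioning on the last $n-qm$ steps shows that $Q_n(K)\leq Q_{qm}(K)$. We group the first $qm$ steps into $q$ blocks of length $m$ and apply Proposition~\ref{lo} to the products over the blocks. This gives
$$Q_n(K)\leq\P(\eta_1+\cdots+\eta_q\in(-k,k]).$$
The right-hand side is $O(n^{-1/2})$ by the local limit theorem, since $k$, $m$ and $\theta$ do not depend on $n$. \qed

\medskip
We now turn to recurrence, and first list the published results that will be used.

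\begin{itemize}
\item[(A)] If $\mu$ is adapted and recurrent, then the walk almost surely visits every non-empty open set infinitely often \cite{GKR}. It follows that open subgroups of a recurrent group are recurrent: consider the successive visits to the subgroup. Quotients of a recurrent group are clearly recurrent.
\item[(B)] If the simple random walk on a connected, locally finite, vertex-transitive graph is recurrent, then balls of radius $r$ have $O(r^2)$ vertices. A finitely generated recurrent group has a subgroup of finite index isomorphic to $\Z^d$ with $d\leq2$. See \cite[Theorems 5.13 and 3.24]{W}.
\item[(C)] A recurrent group has at most quadratic growth if it is a connected Lie group \cite{Ba} or a closed subgroup of some $GL_N(\R)$ \cite{GR}.
\item[(D)] A compactly generated group $H$ of at most quadratic growth has a compact normal subgroup $W$ such that $H/W$ is isomorphic to a closed cocompact group of isometries of $\R^m$, for some $m\leq2$. This is Losert's structure theorem \cite{L} combined with Guivarc'h's formula for the degree of growth \cite{G}.
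\item[(E)] If $H$ is compact modulo its identity component, then it has a compact normal subgroup whose quotient is a Lie group with finitely many components \cite{MZ}.
\end{itemize}

We also use two standard facts about growth \cite{G}. The degree of growth of a compactly generated group is unchanged on passing to an open subgroup of finite index, or on dividing by a compact normal subgroup. A non-unimodular group does not have polynomial growth.

Let $G$ act on the real Hilbert space $L^2(G)$ by the isometries $(gf)(x)=f(g^{-1}x)$. Put $Pf=\int gf\,d\mu(g)$ and
$$\En(f)=\langle f-Pf,f\rangle=\frac12\int\|gf-f\|^2\,d\mu(g).$$
For a compact subgroup $U$ with Haar probability measure $du$, let $\Pi_Uf=\int_Uuf\,du$. This is the orthogonal projection onto the functions that are constant on each coset $Ux$.

\begin{lemma}\label{average}
Let $\mu$ be adapted and let $U$ be a compact open subgroup of $G$. For every $s\in G$ there is a constant $C$ such that
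$$\|s\Pi_Uf-\Pi_Uf\|^2\leq C\,\En(f)\qquad\text{for all } f\in L^2(G).$$
\end{lemma}

\pf{Lemma~\ref{average}}
Let $\nu$ be the average of the distributions of $X_1$ and $X_1^{-1}$, and put $\sigma=\sum_{j\geq1}2^{-j}\nu^j$. Since $\mu$ is adapted, $\sigma$ gives positive mass to every non-empty open set. From $\|g_1\cdots g_jf-f\|\leq\sum_i\|g_if-f\|$ and the Cauchy--Schwarz inequality we obtain
\begin{equation}\label{sigma}
\int\|gf-f\|^2\,d\sigma(g)\leq\sum_{j\geq1}2^{-j}\cdot2j^2\,\En(f)=12\,\En(f).
\end{equation}

Let $U'=U\cap sUs^{-1}$, a compact open subgroup. Both $\Pi_Uf$ and $s\Pi_Uf$ are invariant under $U'$. Matching $u$ with $su$, we can therefore write
\begin{equation}\label{match}
s\Pi_Uf-\Pi_Uf=\int_U\big(\Pi_{U'}(suf)-\Pi_{U'}(uf)\big)\,du .
\end{equation}
The compact set $U\cup sU$ meets only finitely many cosets $U'x$. Let $\delta>0$ be the least of their $\sigma$-measures.

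Take $x\in U\cup sU$. By (\ref{sigma}) there is $g\in U'x$ with $\|gf-f\|^2\leq12\,\En(f)/\delta$. Since $\Pi_{U'}(xf)=\Pi_{U'}(gf)$, it follows that
$$\|\Pi_{U'}(xf)-\Pi_{U'}f\|^2\leq12\,\En(f)/\delta .$$
Using this for $x=u$ and $x=su$ in (\ref{match}) proves the lemma with $C=48/\delta$. \qed

\pf{Proposition~\ref{td}}
By van Dantzig's theorem $G$ has a compact open subgroup $U$, and we normalise $|U|=1$. Choose a compact symmetric generating set $L$ with $U\subset L=ULU$, and write it as a disjoint union of cosets $Us_1,\ldots,Us_d$. Form the Cayley--Abels graph: its vertices are the cosets $Ux$, and the neighbours of $Ux$ are the other cosets contained in $Lx$. This graph is connected and locally finite, and $G$ acts transitively on it from the right.

For $h\in L^2(G)$ constant on the cosets $Ux$, put
$$\mathcal D(h)=\sum_{Ux}|Ux|\sum_{Uy\subset Lx}(h(y)-h(x))^2=\sum_{i=1}^d\|s_i^{-1}h-h\|^2 .$$
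We claim that there is a constant $C_1$ such that every such $h$ satisfies
\begin{equation}\label{cap}
h(1)^2\leq C_1\mathcal D(h).
\end{equation}

Suppose first that $G$ is unimodular. Then $|Ux|=1$ for all $x$, so $\mathcal D$ is twice the Dirichlet form of the graph, and a ball of radius $r\geq1$ has $|L^r|$ vertices. Every compact set lies in a power of $L$, so by assumption $|L^r|$ is not $O(r^2)$. By (B) the graph is transient. The capacity criterion \cite[Theorem 2.12]{W} gives (\ref{cap}) for finitely supported $h$. It extends to square summable $h$ because the degrees are bounded.

If $G$ is not unimodular, there is $s\in L$ with $\lambda=|Us|>1$, and $|Us^j|=\lambda^j$. The cosets $Us^j$, $j\geq0$, form an infinite path in the graph. Therefore
$$\sum_{j\geq0}\lambda^j\big(h(s^{j+1})-h(s^j)\big)^2\leq\mathcal D(h).$$
Also $h(s^j)\to0$, since $\lambda^jh(s^j)^2\leq\|h\|^2$. Now (\ref{cap}) follows from the Cauchy--Schwarz inequality, with $C_1=\sum_{j\geq0}\lambda^{-j}$.

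Apply (\ref{cap}) to $h=\Pi_Uf$, for which $h(1)=\langle f,\mathbf 1_U\rangle$. Together with Lemma~\ref{average} for $s_1^{-1},\ldots,s_d^{-1}$, this gives a constant $C_2$ such that
\begin{equation}\label{hardy}
\langle f,\mathbf 1_U\rangle^2\leq C_2\,\En(f)\qquad\text{for all } f\in L^2(G).
\end{equation}
For $0<t<1$ take $f=\sum_{n\geq0}t^nP^n\mathbf 1_U$, so that $f-tPf=\mathbf 1_U$. Since $\langle P^n\mathbf 1_U,\mathbf 1_U\rangle=\mu^n(U)$, we have
$$\sum_{n\geq0}t^n\mu^n(U)=\langle f,\mathbf 1_U\rangle=(1-t)\|f\|^2+t\,\En(f)\geq\frac{t}{C_2}\langle f,\mathbf 1_U\rangle^2 .$$
Thus the sum on the left is at most $C_2/t$. Letting $t\to1$ we get $\sum_n\mu^n(U)<\infty$, and by (A) the measure $\mu$ is not recurrent. \qed

\pf{Theorem~\ref{rec}}
Let $G$ be recurrent. Every compact set lies in a compactly generated open subgroup, so by (A) we may assume that $G$ is compactly generated. We are also free to pass to an open subgroup of finite index and to divide by a compact normal subgroup. We shall use these operations to reach a closed subgroup of some $GL_N(\R)$, to which (C) applies.

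Let $G^0$ be the identity component of $G$. The group $G/G^0$ is recurrent, so it has at most quadratic growth by Proposition~\ref{td}. By (D), its quotient by a compact normal subgroup is a totally disconnected Lie group, and hence is discrete. So $G$ has an open normal subgroup $H$ with $H/G^0$ compact.

The group $H$ is recurrent and compactly generated. The identity component of the Lie quotient given by (E) is an open subgroup of finite index, so it is recurrent too. By (C), the group $H$ has at most quadratic growth. Let $W$ be the subgroup of $H$ given by (D). A cocompact group of Euclidean isometries has no non-trivial compact normal subgroup, because the fixed points of such a subgroup would form a non-empty proper invariant affine subspace. Thus $W$ is the largest compact normal subgroup of $H$, and so it is normal in $G$.

After dividing by $W$, we may assume that $G$ is a Lie group and that $H$ has finitely many components. Then $G^0$ is a closed, connected, cocompact group of isometries of $\R^m$ with $m\leq2$. That is, $G^0=\R^m$ or $G^0=\R^2\rtimes SO(2)$. The group $G/G^0$ is finitely generated and recurrent. By (B) we may pass to a subgroup of finite index and assume that $G/G^0=\Z^d$ with $d\leq2$. If $m=0$ there is nothing left to prove. Otherwise there are three cases.

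\emph{Case 1: $G^0=\R^2\rtimes SO(2)$.} The adjoint representation of $G^0$ is faithful and has closed image. Hence $g\mapsto(\operatorname{Ad}g,\,gG^0)$ identifies $G$ with a closed subgroup of $GL_3(\R)\times\Z^d$, and (C) applies.

\emph{Case 2: $G^0=\R^m$ and $d\leq1$.} Here $G=\R^m\rtimes\Z^d$. Its affine action on $\R^m$ and its projection to $\Z^d$ identify it with a closed subgroup of $GL_{m+1}(\R)\times\Z^d$, and (C) applies.

\emph{Case 3: $G^0=\R^m$ and $d=2$.} For each $a\in G\setminus G^0$ the open subgroup $\R^m\rtimes\langle a\rangle$ is recurrent. By Case 2 it has at most quadratic growth, and in particular it is unimodular. The set $\{va^j:v\in\R^m,\ \|v\|\leq r,\ |j|\leq r\}$ then has measure at least a constant times $r^{m+1}$, and it lies in the $O(r)$-th power of a fixed compact set. So $m=1$, and by unimodularity $a$ acts on $\R$ as $\pm1$.

Passing to a subgroup of index at most $2$, we may assume that $G^0=\R$ is central. Let $a,b$ lift a basis of $G/G^0$. If they commute, then $G\cong\R\times\Z^2$. If not, we rescale $G^0$ so that their commutator is the real number $1$. Then $G$ is isomorphic to the group of matrices
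$$\begin{pmatrix}1&i&z\\0&1&j\\0&0&1\end{pmatrix},\qquad i,j\in\Z,\ z\in\R .$$
Both groups are closed linear groups, and (C) applies once more. This proves that recurrent groups have at most quadratic growth.

Conversely, let $G$ have at most quadratic growth, so that it is unimodular. Let $K_1\subset K_2\subset\cdots$ be compact symmetric neighbourhoods of the identity with union $G$. Fix $j$, and let $\rho(x)$ be the least $r\geq1$ with $x\in K_j^r$, or $\infty$ if there is none. For $R\geq2$ put
$$f(x)=\max\{0,\,1-\log\rho(x)/\log R\}.$$
For $g\in K_j$, the function $gf-f$ is $O(1/(\rho\log R))$ and vanishes where $\rho>R+1$. Summing over dyadic ranges of $\rho$ and using $|K_j^r|=O(r^2)$, we get $\|gf-f\|^2=O(1/\log R)$ uniformly in $g\in K_j$. Taking $R$ large, we obtain $f_j\in L^2(G)$ that equals $1$ on $K_1$ and satisfies $\|gf_j-f_j\|^2\leq1/j$ for all $g\in K_j$.

Let $\mu$ be the mixture of the uniform distributions on the sets $K_j$, with weights $a_j>0$ chosen so that $\|f_j\|^2\sum_{i>j}a_i\leq1/j$. Then $\mu$ is symmetric and adapted, and $\En(f_j)\to0$. Write $\phi=\mathbf 1_{K_1}$. As $P$ is a self-adjoint contraction, the Cauchy--Schwarz inequality gives, for $0<t<1$,
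$$|K_1|^2=\langle f_j,\phi\rangle^2\leq\langle f_j-tPf_j,f_j\rangle\sum_{n\geq0}t^n\langle P^n\phi,\phi\rangle .$$
Letting first $t\to1$ and then $j\to\infty$, we see that $\sum_n\langle P^n\phi,\phi\rangle=\infty$. Since $\langle P^n\phi,\phi\rangle\leq|K_1|\,\mu^n(K_1^2)$, the measure $\mu$ is recurrent. \qed

\end{document}
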